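\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CL}{\Sigma^{\rm CL}}
\let\Im\undefined
\DeclareMathOperator{\Im}{Im}

\begin{document}

\title[The localization length of the Anderson model]
{The localization length and the exact decay of eigenfunctions for the
Anderson model on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Anderson model on $\Z^d$, $d\ge2$, has a deterministic,
direction-dependent localization length. To each energy $E$ in the region
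of complete localization there corresponds a norm $\gamma_E$ on $\R^d$.
Almost surely, every eigenfunction $\psi$ whose eigenvalue $E$ lies in this
region satisfies $\log|\psi(x)|=-\gamma_E(x)+O(|x|^{1/2+\epsilon})$, with
no exceptional sites. For the Green's function, the rate $\gamma_E$ exists
at almost every energy and at every disorder, and it is nonzero exactly in
the localization region. There, its value along an axis is the limit of the
smallest positive Lyapunov exponents of cylinders of growing width. The
rank one dependence of the resolvent on each coupling constant yields a
noncancellation estimate, which takes the place of positivity and of
transfer matrices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: The localization length in several dimensions}
\label{sec:intro}

The Anderson model describes an electron in a disordered solid. This article
concerns the rate at which its localized eigenfunctions decay. The
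Hamiltonian is
\begin{equation}\label{eq:H}
 (H_\omega\psi)(x)=\sum_{y\sim x}\psi(y)+\omega_x\psi(x)
\end{equation}
on $\ell^2(\Z^d)$, $d\ge2$, where $y\sim x$ means that $x$ and $y$ are
nearest neighbors. We write $G(x,y;z)$ for the kernel of
$(H_\omega-z)^{-1}$, $|x|$ for the maximum norm, and $\be_1$ for the first
coordinate vector.

The \emph{region of complete localization} $\CL$ is the set of $E\in\R$ that
have a complex neighborhood $\mathcal U$ on which, for some $A,\mu>0$,
\begin{equation}\label{eq:FM}
 \E\{|G(x,y;z)|^{1/5}\}\le Ae^{-\mu|x-y|},
 \qquad z\in\mathcal U,\quad \Im z>0,\quad x,y\in\Z^d .
\end{equation}
The exponent $1/5$ is only a convenient choice. This open set is all of $\R$
at large disorder, and it contains neighborhoods of the spectral edges at
any disorder. In $\CL$ the spectrum is pure point and the eigenfunctions
decay exponentially. We refer to \cite{AM,ASFH,AW} for these facts, and to
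\cite{FS,GK} for the approach through multiscale analysis.

All of these results are upper bounds. The picture going back to Anderson
\cite{And} says more: an eigenfunction should decay at a definite rate, the
inverse of the \emph{localization length}, which depends on the energy but
not on the sample. For $d=1$ this is true, and the rate is the Lyapunov
exponent of the transfer matrices \cite{CS,CL}. For $d\ge2$ there are no
transfer matrices of fixed size. Moreover, inside the spectrum the Green's
function is a sum of amplitudes of both signs, so the subadditivity
arguments that work for positive kernels do not apply. To our knowledge, the
existence of the rate has remained open for $d\ge2$, even at large disorder.
In this paper we prove that it exists.

The starting point is an idea from the work of Hislop, Kirsch, and Krishna
\cite{HKK} on random point interactions. They use Krein's formula to display
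the variation of one coupling constant as an explicit rank one perturbation
of the resolvent. Averaging over that constant, in the manner of \cite{CGK},
they show that two eigenvalues are unlikely to be close. We use the same two
steps to show that two amplitudes are unlikely to cancel. The result is the
estimate
\begin{equation}\label{eq:key}
 \Pp\{|G(x,w;z)|<\delta\,|G(x,y;z)|\,|G(y,w;z)|\}\le C\delta ,
\end{equation}
uniform in $x,y,w$, and $z$. It says that $-\log|G|$ obeys the triangle
inequality up to an error of order one. Green's formula supplies a converse
inequality, and together they make $-\log|G|$ behave like the passage time
of first passage percolation.

We make one assumption, which puts no restriction on the strength of the
disorder.

\begin{description}
\item[{[H1]}] The variables $\omega_x$ are independent and share a bounded
density $\rho$ of compact support.
\end{description}

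We call $z$, with $\Im z\ge0$, \emph{regular} if $G(x,y;z+i\eta)$ converges
in probability as $\eta\downarrow0$ for all $x,y$, and we denote the limit
by $G(x,y;z)$. Every $z$ with $\Im z>0$ is regular. So is almost every real
energy, by the theorems of Fatou and Fubini, and so is every $E\in\CL$, by
Lemma \ref{lem:boundary}.

\begin{theorem}\label{thm:green}
Assume {\rm[H1]}.
\begin{enumerate}
\item[(i)] For every regular $z$ there is a deterministic seminorm
$\gamma_z$ on $\R^d$ such that
\begin{equation}\label{eq:shape}
 \lim_{n\to\infty}\frac1n\,\E\Big\{\max_{|x|\le n}
 \big|\log|G(0,x;z)|+\gamma_z(x)\big|\Big\}=0 .
\end{equation}
It is invariant under permutations and sign changes of the coordinates, and
it is either a norm or identically zero.
\item[(ii)] For a regular real energy $E$, $\gamma_E$ is a norm if and only
if $E\in\CL$.
\item[(iii)] The function $(E,x)\mapsto\gamma_E(x)$ is continuous on
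$\CL\times\R^d$. For compact $I\subset\CL$ and $\epsilon,K>0$ there is
$C<\infty$ such that, for all $E\in I$ and $x\ne0$,
\begin{equation}\label{eq:rate}
 \Pp\big\{\big|\log|G(0,x;E)|+\gamma_E(x)\big|>|x|^{1/2+\epsilon}\big\}
 \le C|x|^{-K}.
\end{equation}
\end{enumerate}
\end{theorem}

The localization length in the direction of a unit vector $v$ is
$1/\gamma_E(v)$. Our main result is that it governs every eigenfunction.

\begin{theorem}\label{thm:main}
Assume {\rm[H1]}. With probability one, the following holds for all
eigenvalues $E$ of $H_\omega$ simultaneously. The eigenvalue is simple, and
its eigenfunction $\psi$ has no zeros. If $E\in\CL$, then for every
$\epsilon>0$ there is $C_{\psi,\epsilon}<\infty$ such that
\begin{equation}\label{eq:ef1}
 \big|\log|\psi(x)|+\gamma_E(x)\big|
 \le C_{\psi,\epsilon}(1+|x|)^{1/2+\epsilon}
 \qquad\text{for all }x\in\Z^d .
\end{equation}
If $E\notin\CL$, then $\psi$ decays exponentially in no direction. More
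precisely,
\begin{equation}\label{eq:ef2}
 \liminf_{n\to\infty}\frac1n\max_{|x|\le n}\big|\log|\psi(x)|\big|=0 .
\end{equation}
\end{theorem}

In numerical work, following MacKinnon and Kramer \cite{MK} and Pichard and
Sarma \cite{PS}, the localization length is obtained in another way. One
considers \eqref{eq:H} on the cylinder $X_W:=\Z\times(\Z/W\Z)^{d-1}$,
computes the smallest positive Lyapunov exponent $\gamma^{(W)}(E)$ of its
transfer matrices, and lets $W\to\infty$. This limit exists and gives the
same quantity.

\begin{theorem}\label{thm:cyl}
Assume {\rm[H1]} and let $E\in\CL$. For every $\epsilon>0$,
\[
 \gamma^{(W)}(E)=\gamma_E(\be_1)+O(W^{-1/2+\epsilon})
 \qquad\text{as }W\to\infty .
\]
\end{theorem}

The closest earlier results are the shape theorems of Sznitman \cite{Sz} and
Zerner \cite{Ze} for the Green's function of a nonnegative random potential.
They hold at and below the bottom of the spectrum, where the Green's
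function is positive and the triangle inequality comes from the Markov
property. On trees the Green's function factorizes along paths, and decay
rates inside the spectrum were studied by Aizenman and Warzel \cite{AWtree}.
Goldsheid and Sodin \cite{GS} obtained lower bounds for eigenfunctions on a
strip of fixed width. On $\Z^d$, the unique continuation principles of
\cite{DS,LZ} give lower bounds for solutions, but only on a subset of the
sites and not at the true rate. The simplicity of the eigenvalues in Theorem
\ref{thm:main} is not new \cite{Si,JL}. Two recent preprints announce, for
the uniform distribution, pure point spectrum for $d=2$ \cite{O2} and an
interval of absolutely continuous spectrum for $d\ge3$ at weak disorder
\cite{O3}. The first makes no assertion about the decay of eigenfunctions.
On the interval of the second, $\gamma_E$ would vanish by Theorem
\ref{thm:green}(ii). We use neither result.

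Once \eqref{eq:key} is available, we borrow from first passage percolation.
The proof of \eqref{eq:shape} follows the pattern of the shape theorem of
Cox and Durrett \cite{CD}. The exponent $1/2$ in \eqref{eq:rate} is the one
obtained for passage times by Kesten, Talagrand, and Alexander
\cite{Ke,Ta,Al}. We reach it with Talagrand's inequality and a halving
argument due to Burago \cite{Bu}; see also Tessera \cite{Te}. An analogy
between localized states and optimal paths has long been used in physics
\cite{NSS}, and it predicts fluctuations of order $|x|^{1/3}$ for $d=2$
\cite{SOP}. We do not prove that prediction. We also do not treat singular
distributions, or the behavior of $\gamma_E$ at the boundary of $\CL$.

\subsection{Contents of the paper}

Section \ref{sec:identities} collects the identities for Green's functions
that we need. The single-site estimates, including \eqref{eq:key}, are in
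section \ref{sec:single}. The three parts of Theorem \ref{thm:green} are
proved in sections \ref{sec:existence}, \ref{sec:positivity}, and
\ref{sec:errors}. Section \ref{sec:conclusion} passes from Green's functions
to eigenfunctions, and section \ref{sec:cyl} treats cylinders. The appendix,
section \ref{sec:appendix}, contains a proof of the finite-volume criterion
of \cite{ASFH} in the form that we use.

\section{Green's functions and one-parameter variations}
\label{sec:identities}

In this section and the next, $X$ is either $\Z^d$ or a cylinder $X_W$ with
$W\ge3$. We set $\Lambda_r(x):=\{y\in X:|y-x|\le r\}$ and
$\Lambda_r:=\Lambda_r(0)$. For $U\subset X$, let $G_U(x,y;z)$ be the Green's
function of the restriction of $H_\omega$ to $\ell^2(U)$, extended by zero
outside $U\times U$. It is symmetric in $x$ and $y$. We write $G=G_X$ and
usually omit $z$. The boundary $\partial U$ is the set of ordered pairs
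$(u,u')$ with $u\sim u'$, $u\in U$, and $u'\notin U$. Unless other
parameters have been fixed, constants $C,c>0$ depend only on $d$, $\rho$,
and an upper bound for $|z|$.

Let $\Im z>0$, $y\in U$, and $U':=U\setminus\{y\}$. The Schur complement
formula gives Krein's formula for the site $y$:
\begin{equation}\label{eq:krein}
 G_U(x,w)=G_{U'}(x,w)+\frac{\varphi(x)\varphi(w)}{\omega_y-a},
\end{equation}
where
\begin{equation}\label{eq:a}
 a:=z+\sum_{v,v'\sim y}G_{U'}(v,v'),\qquad \varphi(y):=1,\qquad
 \varphi(x):=-\sum_{v\sim y}G_{U'}(x,v)\quad(x\ne y).
\end{equation}
Here $\Im a>0$, and none of $a$, $\varphi$, $G_{U'}$ depends on $\omega_y$.
In particular,
\begin{equation}\label{eq:column}
 G_U(x,y)=\frac{\varphi(x)}{\omega_y-a}.
\end{equation}

The second identity is Green's formula. Let $B$ be finite and $x\in B$.
Suppose that $(H_\omega-z)f_1=\delta_x$ and $(H_\omega-z)f_2=\delta_y$ hold
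at every site of $B$. Summing $f_1H_\omega f_2-f_2H_\omega f_1$ over $B$
gives
\begin{equation}\label{eq:green}
 \one_B(y)f_1(y)-f_2(x)
 =\sum_{(u,u')\in\partial B}\big[f_1(u)f_2(u')-f_1(u')f_2(u)\big].
\end{equation}
Only the potential in $B$ enters, so $f_1$ and $f_2$ may be Green's
functions of different operators that agree in $B$. The formula is
deterministic, so $B$ may depend on $\omega$.

Let $E$ be real and regular. Almost surely, the kernel $G(x,y;E)$ is
symmetric and satisfies $(H_\omega-E)G(\cdot,y)=\delta_y$ pointwise. It is
also covariant under the symmetries of $X$. For finite $U$ the kernel
$G_U(x,y;E)$ exists almost surely, because the determinant is a nonzero
polynomial in $\omega$. An upper bound for the probability of a strict
inequality between Green's functions passes to limits in probability. Hence
the unconditional estimates of section \ref{sec:single}, which we prove for
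$\Im z>0$, also hold for these kernels.

\begin{lemma}\label{lem:boundary}
Suppose that \eqref{eq:FM} holds on $X$ for an open set $\mathcal U$. Then
every $E\in\mathcal U\cap\R$ is regular and \eqref{eq:FM} holds at $z=E$.
The kernel $G(x,y;E)$ is continuous in probability as a function of $E$.
\end{lemma}

\begin{proof}
Let $z,z'\in\mathcal U$ lie in the upper half-plane. The resolvent identity
and the Cauchy--Schwarz inequality give
\begin{align*}
 \E\{|G(x,y;z)-G(x,y;z')|^{1/10}\}
 &\le|z-z'|^{1/10}\sum_w\E\{|G(x,w;z)G(w,y;z')|^{1/10}\}\\
 &\le|z-z'|^{1/10}\sum_wAe^{-\mu|x-w|/2}.
\end{align*}
This proves convergence and continuity. The bound at $E$ follows from
Fatou's lemma.
\end{proof}

\section{Single-site estimates: A priori, noncancellation, and nearest
neighbor estimates}\label{sec:single}

We repeatedly use the bound
$\Pp\{|\omega_y-\zeta|<\delta\}\le2\|\rho\|_\infty\delta$, for $\zeta\in\C$
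independent of $\omega_y$.

\subsection{A priori estimate}

The first estimate is due to Aizenman and Molchanov \cite{AM}. We include
its short proof.

\begin{lemma}\label{lem:apriori}
Conditionally on all the variables other than $\omega_x$ and $\omega_y$, we
have $\Pp\{|G_U(x,y)|>t\}\le C/t$.
\end{lemma}

\begin{proof}
For $x=y$ this follows from $G_U(y,y)=(\omega_y-a)^{-1}$. For $x\ne y$,
formulas \eqref{eq:krein} and \eqref{eq:column} give
\[
 G_U(x,y)^2=G_U(y,y)\big(G_U(x,x)-G_{U'}(x,x)\big).
\]
If $|G_U(x,y)|>t$, one of the three diagonal entries on the right exceeds
$t/2$ in modulus.
\end{proof}

\subsection{Noncancellation estimate}

The two terms in \eqref{eq:krein} are the amplitudes for traveling from $x$
to $w$ without visiting $y$ and by way of $y$. Only the second depends on
$\omega_y$, and this is what prevents them from canceling.

\begin{prop}\label{prop:key}
For all $x,y,w\in U$ and $\delta>0$,
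\[
 \Pp\{|G_U(x,w)|<\delta\,|G_U(x,y)G_U(y,w)|\}\le8\|\rho\|_\infty\delta .
\]
\end{prop}

\begin{proof}
Fix all the variables except $\omega_y$. If $\varphi(x)\varphi(w)=0$, the
event is empty. Otherwise put $u:=\omega_y-a$ and
$\beta:=G_{U'}(x,w)/(\varphi(x)\varphi(w))$. By \eqref{eq:krein} and
\eqref{eq:column},
\[
 \frac{G_U(x,w)}{G_U(x,y)G_U(y,w)}=u(1+\beta u).
\]
Suppose that $|u(1+\beta u)|<\delta$. If $|1+\beta u|\ge1/2$, then
$|u|<2\delta$. If not, then $|\beta u|>1/2$, and
\[
 |u+\beta^{-1}|=\frac{|u(1+\beta u)|}{|\beta u|}<2\delta .
\]
So $\omega_y$ is within $2\delta$ of one of two points that do not depend on
it.
\end{proof}

\subsection{Nearest neighbor estimate}

\begin{lemma}\label{lem:nn}
If $x\sim y$, then $\Pp\{|G(x,y)|<\delta\}\le C\delta^c$.
\end{lemma}

\begin{proof}
We first estimate the effect of deleting a site $w\in U\setminus\{x,y\}$.
Apply \eqref{eq:krein} at $w$, with $U'=U\setminus\{w\}$. If
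$G_{U'}(x,y)\ne0$, then
\[
 G_U(x,y)=G_{U'}(x,y)\,\frac{\omega_w-a'}{\omega_w-a}
\]
for some $a'\in\C$ independent of $\omega_w$. We have
$|\omega_w-a'|\ge t$ outside an event of probability $Ct$. By \eqref{eq:a},
Lemma \ref{lem:apriori}, and the boundedness of $\omega_w$, we also have
$|\omega_w-a|\le1/t$ outside an event of probability $Ct$. Hence
\[
 \Pp\{|G_U(x,y)|<t^2|G_{U'}(x,y)|\}\le Ct .
\]
Starting with $U=X$, delete one by one the other neighbors of $x$ and $y$.
There are at most $4d$ of them. After that, $\{x,y\}$ is a connected
component, and the modulus of the Green's function is
$|(\omega_x-z)(\omega_y-z)-1|^{-1}\ge c$. Therefore
$\Pp\{|G(x,y)|<ct^{8d}\}\le Ct$ for $t\le1$.
\end{proof}

\subsection{The approximate metric}

Let $z$ be regular. Lemma \ref{lem:nn} and Proposition \ref{prop:key},
applied along a path, show that almost surely $G(x,y)\ne0$ for all $x,y$. We
define
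\[
 D(x,y):=-\log|G(x,y)|,\qquad
 T(x,y,w):=\big(D(x,w)-D(x,y)-D(y,w)\big)_+ .
\]
Lemma \ref{lem:apriori} and Proposition \ref{prop:key} become
\begin{equation}\label{eq:tails}
 \Pp\{D(x,y)<-t\}\le Ce^{-t},\qquad \Pp\{T(x,y,w)>t\}\le Ce^{-t}.
\end{equation}
Let $T^*_r$ be the maximum of $T$ over triples in $\Lambda_r$, and let
$\|\cdot\|_q$ be the norm of $L^q(\Pp)$. Any $x$ and $y$ are joined by a
path with at least one and at most $d|x-y|+2$ steps. From this,
\eqref{eq:tails}, and Lemma \ref{lem:nn}, we obtain for all $q<\infty$
\begin{equation}\label{eq:moments}
 \|D(x,y)\|_q\le C_q(1+|x-y|),\qquad \|T^*_r\|_q\le C_q\log(r+2).
\end{equation}
Choose a constant $C_0$ larger than all the expectations $\E\{T(x,y,w)\}$
and $\E\{-D(x,y)\}$, and set $g(x):=\E\{D(0,x)\}+C_0$. By translation
invariance,
\begin{equation}\label{eq:subadd}
 0\le g(x)\le C(1+|x|),\qquad g(x+y)\le g(x)+g(y).
\end{equation}

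\section{Existence of the decay rate}\label{sec:existence}

In sections \ref{sec:existence}--\ref{sec:conclusion} we take $X=\Z^d$. No
localization is assumed in this section.

\begin{proof}[Proof of Theorem \ref{thm:green}(i)]
1. \emph{The seminorm.} By \eqref{eq:subadd}, for $x\in\Z^d$ we may define
\begin{equation}\label{eq:gamma}
 \gamma(x):=\lim_{k\to\infty}\frac{g(kx)}k=\inf_{k\ge1}\frac{g(kx)}k .
\end{equation}
This function is subadditive, homogeneous, and bounded by $C|x|$. It is
invariant under permutations and sign changes of the coordinates. It
therefore extends, by homogeneity and continuity, to a seminorm
$\gamma=\gamma_z$ on $\R^d$ with the same symmetries. Suppose that
$\gamma(x)=0$ and $x_j\ne0$. Subtracting from $x$ its reflection in the
$j$th coordinate shows that $\gamma$ vanishes on the $j$th axis. It then
vanishes on every axis, and so identically.

\smallskip\noindent
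2. \emph{Convergence along rays.} Fix $x\in\Z^d\setminus\{0\}$ and $m\ge1$,
and let $p:=\lfloor k/m\rfloor$. Then $D(0,kx)$ is at most
\[
 \sum_{j=0}^{p-1}D\big(jmx,(j+1)mx\big)+D(pmx,kx)
\]
plus $p$ terms of the form $T$. The shift by $mx$ is ergodic, so the $L^1$
ergodic theorem gives
\[
 \limsup_{k\to\infty}\E\Big\{\Big(\frac{D(0,kx)}k
 -\frac{\E\{D(0,mx)\}}m\Big)_+\Big\}\le\frac{C_0}m .
\]
Letting $m\to\infty$, we find that the positive part of
$D(0,kx)/k-\gamma(x)$ tends to zero in $L^1$. Its mean tends to zero by
\eqref{eq:gamma}. Hence $D(0,kx)/k\to\gamma(x)$ in $L^1$.

\smallskip\noindent
3. \emph{A maximal estimate.} We claim that, for integers $r\ge1$,
\begin{equation}\label{eq:max}
 \Big\|\max_{|y|\le r}D(0,y)_+\Big\|_{2d}\le Cr .
\end{equation}
Choose $J$ with $r<2^J\le2r$. For $y\in\Lambda_r$, obtain $y_j$ by rounding
each coordinate of $y$ toward zero to a multiple of $2^j$. Then $y_0=y$,
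$y_J=0$, and $|y_j-y_{j+1}|\le2^j$. We have
\[
 D(0,y)\le\sum_{j<J}D(y_j,y_{j+1})+JT^*_r .
\]
As $y$ varies, the pair $(y_j,y_{j+1})$ takes at most $C2^{d(J-j)}$ values.
By \eqref{eq:moments}, the maximum of $|D(y_j,y_{j+1})|$ over these values
has $L^{2d}$ norm at most $C2^{(J-j)/2}2^j$. Summing over $j$ proves
\eqref{eq:max}.

\smallskip\noindent
4. \emph{Uniformity in the direction.} Fix $N$, let $n\ge N$, and put
$k:=\lceil n/N\rceil$. Each $y\in\Lambda_n$ satisfies $|y-kx|\le k$ for some
$x\in\Lambda_N$. For such an $x$,
\[
 |D(0,y)-\gamma(y)|\le|D(0,kx)-k\gamma(x)|+D(kx,y)_++T^*_{2n}+Ck .
\]
By step 2, the maximum of the first term over $x\in\Lambda_N$ is $o(n)$ in
$L^1$. By \eqref{eq:max}, the maximum of the second term has expectation at
most $C(2N+1)^{1/2}k$. The upper limit of the expression in
\eqref{eq:shape} is therefore at most $CN^{-1/2}$, and $N$ is arbitrary.
\end{proof}

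\section{Positivity of the decay rate and complete localization}
\label{sec:positivity}

The estimate \eqref{eq:shape} describes typical samples and contains no
information on the probability of exceptions. Nevertheless, it implies
\eqref{eq:FM} whenever $\gamma_E\ne0$. The passage from a probability close
to one to a much stronger bound is in the spirit of the bootstrap analysis
of \cite{GK}, but here one step suffices. Define
\[
 \kappa_L(z):=\max_{|u|=L}\E\{|G_{\Lambda_L}(0,u;z)|^{1/5}\}.
\]
We use the following version of the criterion of Aizenman, Schenker,
Friedrich, and Hundertmark \cite{ASFH}, which is proved in section
\ref{sec:appendix}.

\begin{lemma}\label{lem:criterion}
There is a constant $C_1=C_1(d,\rho)$ with the following property. If
$L\ge1$, $E\in\R$, and
\begin{equation}\label{eq:criterion}
 C_1L^{3(d-1)}\kappa_L(E)<\tfrac12 ,
\end{equation}
then \eqref{eq:FM} holds in a neighborhood of $E$, both on $\Z^d$ and on
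every cylinder $X_W$ with $W\ge2L+7$.
\end{lemma}

\begin{prop}\label{prop:positive}
If $E\in\R$ is regular and $\gamma_E$ is a norm, then \eqref{eq:criterion}
holds for some $L$.
\end{prop}

\begin{proof}
1. \emph{Good boxes.} Let $B=\Lambda_R$, $x\in B$, and $|u|=R$. Formula
\eqref{eq:green} with $f_1=G(\cdot,x)$ and $f_2=G_B(\cdot,u)$ gives
\begin{equation}\label{eq:dirichlet}
 |G_B(x,u)|\le\Big(1+|\partial B|\max_v|G_B(v,u)|\Big)
 \max_{R\le|w|\le R+1}|G(x,w)| .
\end{equation}
Choose $c_1,c_2>0$ with $c_1|x|\le\gamma_E(x)\le c_2|x|$, and an integer $M$
with $c_1M\ge c_2+4$. For a large integer $\ell$, call $p\in\ell\Z^d$
\emph{good} if
\[
 |G_{\Lambda_{M\ell}(p)}(x,u)|\le e^{-\ell}
 \qquad\text{whenever }|x-p|\le\ell\text{ and }|u-p|=M\ell .
\]
Otherwise call $p$ \emph{bad}. By \eqref{eq:shape} and \eqref{eq:moments},
with probability tending to one as $\ell\to\infty$,
\[
 D(x,w)\ge D(0,w)-D(0,x)-T^*_{M\ell+1}\ge(c_1M-c_2-1)\ell\ge3\ell
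\]
for all $|x|\le\ell$ and $M\ell\le|w|\le M\ell+1$. By \eqref{eq:dirichlet}
and Lemma \ref{lem:apriori}, the probability $\theta_\ell$ that a given
point is bad tends to zero.

\smallskip\noindent
2. \emph{Bad points do not percolate.} Say that $p,p'\in\ell\Z^d$ are
adjacent if $|p-p'|=\ell$. Among any $\ell$ distinct points of $\ell\Z^d$,
at least $\ell/(4M+1)^d$ have disjoint boxes $\Lambda_{M\ell}(p)$. So the
probability that a self-avoiding path of $\ell$ bad points starts at $0$ is
at most
\[
 3^{d\ell}\theta_\ell^{\,\ell/(4M+1)^d}\le e^{-\ell}
\]
for large $\ell$. Put $L:=\ell^3$. Outside an event of probability
$CL^{2d}e^{-\ell/4}$, there is no such path, and all the entries of $G$ and
$G_{\Lambda_L}$ with arguments in $\Lambda_{L+1}$ have modulus at most
$e^{\ell/4}$. We assume this in the next step.

\smallskip\noindent
3. \emph{Crossing one good box.} Let $L\le|y|\le L+1$. Suppose that
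$p\in\Lambda_{2\ell^2}$ is good and $|x-p|\le\ell$. Formula \eqref{eq:green}
on $\Lambda_{M\ell}(p)$, with $f_1=G_{\Lambda_{M\ell}(p)}(\cdot,x)$ and
$f_2=G(\cdot,y)$, gives
\begin{equation}\label{eq:onegood}
 |G(x,y)|\le CL^de^{-3\ell/4}.
\end{equation}
If $0$ is good, this applies to $x=0$. Otherwise the connected cluster of
bad points containing $0$ lies in $\Lambda_{\ell^2}$. Let $B$ be the union
of the cells $p+\{0,\dots,\ell-1\}^d$ over this cluster. If
$(u,u')\in\partial B$, then $u'$ lies in the cell of a good point $p$, and
both $u$ and $u'$ lie in $\Lambda_\ell(p)$. We apply \eqref{eq:green} on
$B$, with $f_1=G(\cdot,0)$ and $f_2=G(\cdot,y)$, and use
\eqref{eq:onegood}. In both cases $|G(0,y)|\le CL^{2d}e^{-\ell/2}$. By
\eqref{eq:dirichlet},
\[
 |G_{\Lambda_L}(0,u)|\le CL^{3d}e^{-\ell/4}\qquad\text{for }|u|=L .
\]
On the exceptional event we use the Cauchy--Schwarz inequality and Lemma
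\ref{lem:apriori}. We obtain $\kappa_L(E)\le CL^de^{-\ell/20}$, which
implies \eqref{eq:criterion} for large $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:green}(ii)]
If $\gamma_E$ is a norm, then $E\in\CL$ by Proposition \ref{prop:positive}
and Lemma \ref{lem:criterion}. Conversely, let $E\in\CL$. Lemma
\ref{lem:boundary} and Jensen's inequality give
$\E\{D(0,x)\}\ge5\mu|x|-5\log A$. Hence $\gamma_E(x)\ge5\mu|x|$.
\end{proof}

\section{Error estimates in the localization regime}\label{sec:errors}

We fix a compact set $I\subset\CL$. By compactness and Lemma
\ref{lem:boundary}, \eqref{eq:FM} holds at all $E\in I$ with common
constants $A$ and $\mu$. We set $m:=5\mu$. All estimates in this section are
uniform in $E\in I$, and constants may depend on $I$ and $\epsilon$. An
event depending on a large integer $n$ has \emph{overwhelming probability}
if its complement has probability $O(n^{-K})$ for every $K$.

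Fix $0<\epsilon<1/10$ and put $\lambda:=n^\epsilon$. Let $\mathcal G_n$ be
the set of configurations for which $G$ is symmetric, satisfies
$(H_\omega-E)G(\cdot,y)=\delta_y$ for all $y$, and obeys
\begin{gather}
 m|x-y|-\lambda\le D(x,y)\le\lambda(1+|x-y|),\label{eq:g1}\\
 D(x,w)\le D(x,y)+D(y,w)+\lambda\label{eq:g2}
\end{gather}
for all $x,y,w\in\Lambda_{n^2}$. By Markov's inequality, \eqref{eq:FM},
\eqref{eq:tails}, and \eqref{eq:moments}, the event $\mathcal G_n$ has
overwhelming probability. We also use a second scale, an integer $\ell$ with
$\frac12n^{1/3}\le\ell\le n^{1/2}$. Throughout, $n$ is large.

\subsection{Nearly optimal chains and locality}

The first lemma provides a substitute for geodesics.

\begin{lemma}\label{lem:chain}
Let $\omega\in\mathcal G_n$ and $|y|\le n$. There are points
$0=x_0,x_1,\dots,x_k=y$ in $\Lambda_{C\lambda n}$, with
$|x_{i+1}-x_i|\le\ell+1$ and $1\le k\le C\lambda n/\ell$, such that
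\begin{equation}\label{eq:chain}
 \sum_{i<k}D(x_i,x_{i+1})\le D(0,y)+4\lambda k .
\end{equation}
Moreover,
\begin{equation}\label{eq:noreturn}
 j-i\le C\lambda(2+|x_i-x_j|)/\ell\qquad\text{for }0\le i<j<k .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $x_i$ has been chosen. If $|x_i-y|\le\ell$, set $x_{i+1}:=y$
and stop. Otherwise apply \eqref{eq:green} on $\Lambda_\ell(x_i)$, with
$f_1=G(\cdot,x_i)$ and $f_2=G(\cdot,y)$. The largest term on the right
provides neighbors $v,v'$ with $\ell\le|v-x_i|\le\ell+1$ and
\[
 D(x_i,v)+D(v',y)\le D(x_i,y)+C\log n .
\]
Set $x_{i+1}:=v$. As long as the points remain in $\Lambda_{n^2/2}$,
\eqref{eq:g1} and \eqref{eq:g2} give $D(v,y)\le D(v',y)+3\lambda$, so that
\begin{equation}\label{eq:step}
 D(x_i,x_{i+1})+D(x_{i+1},y)\le D(x_i,y)+4\lambda .
\end{equation}
Since $D(x_i,x_{i+1})\ge m\ell-\lambda$, each such step lowers $D(\cdot,y)$
by at least $m\ell/2$. This quantity starts below $2\lambda n$ and stays
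above $-\lambda$. So the construction stops within $C\lambda n/\ell$ steps,
before it can leave $\Lambda_{C\lambda n}$. Summing \eqref{eq:step} gives
\eqref{eq:chain}. Finally, for $i<j<k$,
\[
 (j-i)m\ell/2\le D(x_i,y)-D(x_j,y)\le D(x_i,x_j)+\lambda
 \le\lambda(2+|x_i-x_j|). \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:local}
Let $r:=\lceil\lambda^2\ell\rceil$, $x\in\Lambda_{n^2/2}$, and
$|x-y|\le\ell+1$. If $\omega,\omega'\in\mathcal G_n$ agree on
$\Lambda_r(x)$, then $|D_\omega(x,y)-D_{\omega'}(x,y)|\le1$.
\end{lemma}

\begin{proof}
Use \eqref{eq:green} on $\Lambda_r(x)$, with $f_1=G_\omega(\cdot,x)$ and
$f_2=G_{\omega'}(\cdot,y)$. By \eqref{eq:g1},
\[
 |G_\omega(x,y)-G_{\omega'}(x,y)|\le Cr^{d-1}e^{2\lambda-mr}
 \le\tfrac12e^{-\lambda(\ell+2)}\le\tfrac12|G_\omega(x,y)| . \qedhere
\]
\end{proof}

\subsection{Estimation of the fluctuations}

We use Talagrand's inequality \cite[Theorem 4.1.1]{Ta} in the following
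form. Let $\mathcal A$ and $\mathcal B$ be events in a finite product of
probability spaces, with coordinates $\omega_Q$, and let $\tau>0$. Suppose
that for each $\omega\in\mathcal B$ there is a nonzero vector of weights
$\alpha_Q\ge0$ such that
\begin{equation}\label{eq:talagrand}
 \sum_Q\alpha_Q\one\{\omega_Q\ne\omega'_Q\}
 \ge\tau\Big(\sum_Q\alpha_Q^2\Big)^{1/2}
 \qquad\text{for all }\omega'\in\mathcal A .
\end{equation}
Then $\Pp(\mathcal A)\Pp(\mathcal B)\le e^{-\tau^2/4}$.

For $\frac12\le\chi\le1$, let $(F_\chi)$ be the following statement: for
every $\epsilon>0$, uniformly in $|y|\le n$,
\[
 |D(0,y)-\E\{D(0,y)\}|\le n^{\chi+\epsilon}
 \quad\text{with overwhelming probability.}
\]

\begin{prop}\label{prop:fluct}
The statement $(F_{1/2})$ holds.
\end{prop}

\begin{proof}
1. \emph{The induction.} By \eqref{eq:moments}, $(F_1)$ holds. We show that
$(F_\chi)$ implies $(F_{\chi'})$ with $\chi':=2\chi/(2\chi+1)$. This
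suffices, because the iterates $1,\frac23,\frac47,\dots$ decrease to
$\frac12$.

Assume $(F_\chi)$ and take $\ell:=\lfloor n^{1/(2\chi+1)}\rfloor$. Then both
$n/\ell$ and $\ell^\chi(n/\ell)^{1/2}$ are comparable to $n^{\chi'}$. Let
$\mathcal G'_n$ be the subset of $\mathcal G_n$ on which
\begin{equation}\label{eq:g3}
 |D(x,w)-\E\{D(x,w)\}|\le\lambda\ell^\chi
 \qquad\text{for }x,w\in\Lambda_{n^2},\ |x-w|\le\ell+1 .
\end{equation}
By $(F_\chi)$ at the scale $\ell+1$ and a union bound, $\mathcal G'_n$ has
overwhelming probability.

\smallskip\noindent
2. \emph{Comparison of two configurations.} Let $r$ be as in Lemma
\ref{lem:local}, and partition $\Z^d$ into cubes of $r^d$ sites. For each
cube $Q$ that meets $\Lambda_{n^2}$, regard the restriction $\omega_Q$ as
one coordinate. The remaining variables form one further coordinate, which
will have weight zero.

Let $\omega\in\mathcal G'_n$ and $|y|\le n$, and take the chain of Lemma
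\ref{lem:chain}. Let $\alpha_Q$ be the number of $i<k$ for which
$\Lambda_r(x_i)$ meets $Q$. Each of these boxes meets at most $3^d$ cubes,
so $\sum_Q\alpha_Q\le3^dk$. The points $x_i$ counted by one $\alpha_Q$ are
within distance $3r$ of each other, so $\alpha_Q\le C\lambda^3$ by
\eqref{eq:noreturn}. Thus
\begin{equation}\label{eq:alpha}
 \sum_Q\alpha_Q^2\le C\lambda^4n/\ell .
\end{equation}
Now let $\omega'\in\mathcal G'_n$. We bound $D_{\omega'}(0,y)$ by applying
\eqref{eq:g2} along the chain of $\omega$. If the two configurations agree
on $\Lambda_r(x_i)$, the cost of the $i$th step changes by at most $1$, by
Lemma \ref{lem:local}. Otherwise it changes by at most $2\lambda\ell^\chi$,
by \eqref{eq:g3}. Together with \eqref{eq:chain}, this gives
\begin{equation}\label{eq:compare}
 D_{\omega'}(0,y)\le D_\omega(0,y)+6\lambda k
 +2\lambda\ell^\chi\sum_Q\alpha_Q\one\{\omega_Q\ne\omega'_Q\}.
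\end{equation}

\smallskip\noindent
3. \emph{Concentration.} Put $\Delta:=\lambda^4n^{\chi'}$. For $t\in\R$, let
\[
 \mathcal A:=\mathcal G'_n\cap\{D(0,y)\ge t\},\qquad
 \mathcal B:=\mathcal G'_n\cap\{D(0,y)\le t-\Delta\}.
\]
Since $6\lambda k\le C\lambda^2n^{\chi'}$, estimates \eqref{eq:alpha} and
\eqref{eq:compare} give \eqref{eq:talagrand} with $\tau=c\lambda$. Hence
$\Pp(\mathcal A)\Pp(\mathcal B)\le e^{-c\lambda^2}$. We take $t$ equal to a
median of $D(0,y)$, and then to the median plus $\Delta$. It follows that
$D(0,y)$ is within $\Delta$ of its median with overwhelming probability.
Because $\|D(0,y)\|_2\le Cn$, the mean is within $\Delta+1$ of the median.
As $\epsilon$ is arbitrarily small, $(F_{\chi'})$ follows.
\end{proof}

\subsection{Estimation of the mean}

\begin{prop}\label{prop:mean}
For $0<\epsilon<1/10$ and all $y\in\Z^d\setminus\{0\}$,
\[
 0\le g(y)-\gamma_E(y)\le C|y|^{1/2+2\epsilon}.
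\]
\end{prop}

\begin{proof}
1. The lower bound is part of \eqref{eq:gamma}. For the upper bound it is
enough to prove
\begin{equation}\label{eq:doubling}
 2g(y)-g(2y)\le C|y|^{1/2+2\epsilon},
\end{equation}
because
\[
 g(y)-\gamma_E(y)=\sum_{j\ge0}2^{-j-1}\big(2g(2^jy)-g(2^{j+1}y)\big).
\]
By \eqref{eq:subadd}, we may assume that $n:=2|y|$ is large. Put
$\ell:=\lfloor\sqrt n\rfloor$. By Proposition \ref{prop:fluct} and a union
bound, there is a configuration in $\mathcal G_n$ for which
\begin{equation}\label{eq:typical}
 |D(x,w)-g(w-x)|\le\lambda^2\sqrt n
 \qquad\text{for all }x,w\in\Lambda_{\lambda^2n}.
\end{equation}
For this configuration, take the chain $x_0,\dots,x_k$ of Lemma
\ref{lem:chain} from $0$ to $2y$. Let $\Gamma:[0,k]\to\R^d$ be its piecewise
linear interpolation.

\smallskip\noindent
2. We divide the chain into two halves with the same displacement, as in
\cite{Bu,HR}. For a point $(\sigma_0,\dots,\sigma_d)$ of the unit sphere of
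$\R^{d+1}$, put $t_j:=k\sum_{i<j}\sigma_i^2$. The map
\[
 \sigma\longmapsto\sum_{j=0}^d\operatorname{sign}(\sigma_j)
 \big(\Gamma(t_{j+1})-\Gamma(t_j)\big)\in\R^d
\]
is continuous and odd. It has a zero by the Borsuk--Ulam theorem. At this
zero the $d+1$ increments, whose total is $2y$, fall into two groups that
each sum to $y$.

Let $i_j:=\lfloor t_j\rfloor$ and $v_j:=x_{i_{j+1}}-x_{i_j}$. Each of the
two groups of vectors $v_j$ sums to $y+O(\ell)$. By \eqref{eq:subadd},
\[
 2g(y)\le\sum_{j=0}^dg(v_j)+C\ell .
\]
A term with $i_j=i_{j+1}$ equals $g(0)\le C$. For the other terms we use
\eqref{eq:typical} and \eqref{eq:g2}. With \eqref{eq:chain}, we obtain
\[
 \sum_jg(v_j)\le\sum_{i<k}D(x_i,x_{i+1})+\lambda k+C\lambda^2\sqrt n
 \le D(0,2y)+5\lambda k+C\lambda^2\sqrt n .
\]
Since $k\le C\lambda\sqrt n$, one more use of \eqref{eq:typical} gives
\eqref{eq:doubling}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:green}(iii)]
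Estimate \eqref{eq:rate} follows from Propositions \ref{prop:fluct} and
\ref{prop:mean}. For fixed $x\in\Z^d$, the variable $D(0,x)$ is continuous
in probability as a function of $E\in I$, by Lemma \ref{lem:boundary}. It is
bounded in $L^2$, so $g(x)$ is continuous in $E$. By Proposition
\ref{prop:mean}, the convergence in \eqref{eq:gamma} is uniform on $I$.
Hence $\gamma_E(x)$ is continuous in $E$ for $x\in\Z^d$. Joint continuity
follows from homogeneity and the uniform bound $\gamma_E(x)\le C|x|$.
\end{proof}

\section{Conclusion of the proof of Theorem \ref{thm:main} on
eigenfunctions}\label{sec:conclusion}

Theorem \ref{thm:green} concerns a fixed energy, whereas the eigenvalues are
random. We connect the two by a last one-parameter variation, as in the
argument of Simon and Wolff \cite{SW}. Let $\nu_{y,\omega}$ be the spectral
measure of $H_\omega$ and $\delta_y$. Their spectral averaging formula
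states that, with all the other variables fixed,
\begin{equation}\label{eq:spav}
 \int_\R\nu_{y,\omega}(N)\,d\omega_y=|N|
 \qquad\text{for every Borel set }N\subset\R .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
1. Fix $y\in\Z^d$, and let $\omega^\perp$ denote the variables other than
$\omega_y$. By \eqref{eq:column}, the ratio
\[
 \varphi(x;z)=G(x,y;z)/G(y,y;z)
\]
depends only on $\omega^\perp$ and $z$. Let $S(\omega^\perp)$ be the set of
$E\in\R$ with the following three properties.
\begin{enumerate}
\item[(a)] The limit $\varphi(x;E+i0)$ exists and is nonzero for every $x$.
\item[(b)] As a function of $x$, this limit satisfies \eqref{eq:ef1} for
every $\epsilon>0$ if $E\in\CL$, and it satisfies \eqref{eq:ef2} if
$E\notin\CL$.
\item[(c)] $E$ is not an eigenvalue of the restriction of $H_\omega$ to
$\Z^d\setminus\{y\}$.
\end{enumerate}
These conditions are jointly measurable in $(E,\omega^\perp)$.

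For almost every $E$, the boundary values of $G$ exist almost surely. They
are nonzero by section \ref{sec:single}, so (a) holds almost surely. If such
an $E$ lies in $\CL$, then (b) holds almost surely by \eqref{eq:rate} and
the Borel--Cantelli lemma. If it does not, then $\gamma_E=0$ by Theorem
\ref{thm:green}(i) and (ii). In this case (b) holds because \eqref{eq:shape}
implies almost sure convergence along a subsequence. In both cases, moving
the base point from $0$ to $y$ does not affect the estimates. Condition (c)
excludes only countably many $E$ for each $\omega^\perp$. By Fubini's
theorem, the complement of $S(\omega^\perp)$ has Lebesgue measure zero for
almost every $\omega^\perp$.

\smallskip\noindent
2. By \eqref{eq:spav} and [H1], almost surely $\nu_{y,\omega}$ gives no
weight to this complement. We intersect these events over all $y$.

Let $E$ be an eigenvalue of $H_\omega$, with eigenprojection $P$, and choose
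$y$ with $P\delta_y\ne0$. Then $\nu_{y,\omega}(\{E\})>0$, so
$E\in S(\omega^\perp)$. If $E$ were not simple, some eigenfunction would
vanish at $y$, contradicting (c). So $P$ projects onto a single
eigenfunction $\psi$. Since $-i\eta(H_\omega-E-i\eta)^{-1}$ converges
strongly to $P$,
\[
 \varphi(x;E+i0)=\frac{\langle\delta_x,P\delta_y\rangle}
 {\langle\delta_y,P\delta_y\rangle}=\frac{\psi(x)}{\psi(y)} .
\]
The theorem now follows from (a) and (b).
\end{proof}

\section{Approximation of the decay rate by cylinders}\label{sec:cyl}

We write $G^W$, $D^W$, and $g^W$ for the objects of section \ref{sec:single}
on $X_W$. Let $S_n:=\{n\}\times(\Z/W\Z)^{d-1}$ be the $n$th layer, and let
$\psi_n$ be the restriction of a function $\psi$ to $S_n$. The equation
$H_\omega\psi=E\psi$ on $S_n$ expresses $(\psi_{n+1},\psi_n)$ as the product
of a transfer matrix and $(\psi_n,\psi_{n-1})$. These matrices are
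independent, identically distributed, bounded, and symplectic, so their
Lyapunov exponents are symmetric about zero. By Oseledets' theorem, almost
surely every nonzero solution has an exact exponential growth rate as
$n\to+\infty$, and the rates that occur are the Lyapunov exponents
\cite{CL}.

\begin{proof}[Proof of Theorem \ref{thm:cyl}]
1. \emph{The Lyapunov exponent as a decay rate.} By Theorem
\ref{thm:green}(ii), Proposition \ref{prop:positive}, and Lemma
\ref{lem:criterion}, the bound \eqref{eq:FM} holds near $E$ on $X_W$ for all
large $W$. So $G^W(\cdot,y;E)$ exists and decays exponentially, almost
surely. Let $\Psi_{j,n}$ be the matrix of the entries $G^W(x,y)$ with
$x\in S_n\cup S_{n+1}$ and $y\in S_j\cup S_{j+1}$.

Suppose that $\psi$ is bounded on the layers beyond $S_j$ and solves
$H_\omega\psi=E\psi$ there. Apply \eqref{eq:green} on
$S_{j+1}\cup\dots\cup S_N$ and let $N\to\infty$. For $x$ beyond $S_j$, we
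find
\[
 \psi(x)=\sum_{y\in S_j}
 \big[G^W(x,y)\psi(y+\be_1)-G^W(x,y+\be_1)\psi(y)\big].
\]
Consequently,
\begin{equation}\label{eq:propagate}
 \|(\psi_n,\psi_{n+1})\|\le\|\Psi_{j,n}\|\,\|(\psi_j,\psi_{j+1})\|,
 \qquad n>j .
\end{equation}
The columns of $\Psi_{0,n}$ come from nonzero, exponentially decaying
solutions on the layers beyond $S_1$. Hence a positive exponent exists, and
these columns decay at a rate at least $\gamma^{(W)}$. On the other hand, we
may use \eqref{eq:propagate} with $j=0$ and a solution whose decay rate is
exactly $\gamma^{(W)}$. It follows that
$-n^{-1}\log\|\Psi_{0,n}\|\to\gamma^{(W)}$ almost surely. By
\eqref{eq:tails} and \eqref{eq:moments},
\begin{equation}\label{eq:L2}
 \big\|\log\|\Psi_{0,n}\|\big\|_2\le C(n+\log W),
\end{equation}
so the convergence also holds in $L^1$.

\smallskip\noindent
2. \emph{Bounds at a finite distance.} We apply \eqref{eq:propagate} to
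linear combinations of the functions $G^W(\cdot,y)$, $y\in S_0\cup S_1$.
This gives $\|\Psi_{0,n}\|\le\|\Psi_{j,n}\|\,\|\Psi_{0,j}\|$ for
$1\le j<n$. So the sequence $-\E\{\log\|\Psi_{0,n}\|\}$ is superadditive. It
is bounded above by the subadditive sequence $g^W(n\be_1)$, since
$G^W(n\be_1,0)$ is an entry of $\Psi_{0,n}$. Therefore, for every $n\ge1$,
\begin{equation}\label{eq:sandwich}
 -\frac1n\E\{\log\|\Psi_{0,n}\|\}\le\gamma^{(W)}\le\frac1ng^W(n\be_1).
\end{equation}

\smallskip\noindent
3. \emph{Comparison with $\Z^d$.} Let $0<\epsilon<1/10$,
$n:=\lfloor W^{1-\epsilon}\rfloor$, and $r:=\lfloor W/4\rfloor$. Fix
$y\in S_0\cup S_1$. Identify $\Lambda_{r+1}(y)$ with a box in $\Z^d$, and
couple the two models so that their potentials agree on it. We use
\eqref{eq:green} on $B=\Lambda_r(y)$, with $f_1=G(\cdot,y)$ and
$f_2=G^W(\cdot,x)$. The values of $f_1$ on the boundary are bounded by
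\eqref{eq:FM}, and those of $f_2$ by Lemma \ref{lem:apriori}. With $m$ as in
section \ref{sec:errors}, we have with overwhelming probability
\[
 |G^W(x,y)-\one_B(x)G(x,y)|\le e^{-mr/2}
 \qquad\text{for all }x\in S_n\cup S_{n+1}.
\]
Since $r/n\to\infty$, this error is smaller than
$e^{-2n\gamma_E(\be_1)}$ for large $W$.

For $x\in B\cap(S_n\cup S_{n+1})$, estimate \eqref{eq:rate} gives
$|D(x,y)-\gamma_E(x-y)|\le W^{1/2+\epsilon}$ with overwhelming probability.
Convexity and reflection symmetry give
$\gamma_E(x-y)\ge(n-1)\gamma_E(\be_1)$. After a union bound over $x$ and
$y$, we have with overwhelming probability
\[
 -\log\|\Psi_{0,n}\|\ge n\gamma_E(\be_1)-CW^{1/2+\epsilon},\qquad
 D^W(0,n\be_1)\le n\gamma_E(\be_1)+CW^{1/2+\epsilon}.
\]
By \eqref{eq:L2} and \eqref{eq:moments}, the same bounds hold for the
expectations. Inserting them in \eqref{eq:sandwich} yields
$|\gamma^{(W)}-\gamma_E(\be_1)|\le CW^{-1/2+2\epsilon}$.
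\end{proof}

\section{Appendix: The finite-volume criterion}\label{sec:appendix}

We prove Lemma \ref{lem:criterion} by the method of \cite{ASFH}. We give the
details because the criterion is needed on cylinders as well as on $\Z^d$.
Put $s:=1/5$. The constants in this section depend only on $d$ and $\rho$.

\begin{lemma}\label{lem:reverse}
Let $\Im z>0$, and let $\E'$ denote the expectation over one or two of the
variables $\omega_v$. Then
$\E'\{|G(x,y)|^{2s}\}^{1/2}\le C\,\E'\{|G(x,y)|^s\}$.
\end{lemma}

\begin{proof}
By the resolvent formula for a perturbation of rank at most two,
$G(x,y)=P/Q$, where $P$ and $Q$ are polynomials that are affine in each of
the variables. We may assume $P\ne0$. Let $\|P\|$ be the largest modulus of
a coefficient of $P$. By [H1], $|P|\le C\|P\|$, and for
$(\alpha,\beta)\in\C^2$,
\[
 \Pp\{|\alpha\omega_v+\beta|<\delta\max(|\alpha|,|\beta|)\}\le C\delta .
\]
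Using this bound once for each variable, we get
$\Pp\{|P|<\delta\|P\|\}\le C\delta^{1/2}$. The same estimates hold for $Q$.
Hence, for $t=s$ and $t=2s<1/2$, the expectation $\E'\{|P/Q|^t\}$ is bounded
above and below by constant multiples of $(\|P\|/\|Q\|)^t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:criterion}]
1. Let $\Im z>0$ and $F(x,y):=\E\{|G(x,y;z)|^s\}$. Put
$\Lambda:=\Lambda_L(x)$, $\Lambda^+:=\Lambda_{L+1}(x)$, and
$U:=X\setminus\Lambda^+$. If $X=X_W$ with $W\ge2L+7$, these boxes and their
boundaries are copies of those in $\Z^d$. For $y\in U$, two applications of
the resolvent identity give
\[
 G(x,y)=\sum_{(u,u')\in\partial\Lambda}\ \sum_{(v,v')\in\partial\Lambda^+}
 G_\Lambda(x,u)\,G(u',v)\,G_U(v',y).
\]
The sites $u'$ and $v$ lie in $\Lambda^+\setminus\Lambda$. So the two outer
factors are independent of $\omega_{u'}$ and $\omega_v$, and of each other.
We integrate first over these two variables, using Lemma \ref{lem:apriori},
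and obtain
\begin{equation}\label{eq:app1}
 F(x,y)\le CL^{2(d-1)}\kappa_L(z)
 \max_{(v,v')\in\partial\Lambda^+}\E\{|G_U(v',y)|^s\}.
\end{equation}

\smallskip\noindent
2. To return to the full Green's function, we write
\[
 G_U(v',y)=G(v',y)+\sum_{(w,w')\in\partial\Lambda^+}G_U(v',w')\,G(w,y).
\]
In each product we apply the Cauchy--Schwarz inequality with respect to
$\omega_{v'}$ and $\omega_{w'}$. Lemma \ref{lem:apriori} bounds the first
factor and Lemma \ref{lem:reverse} the second, so that
$\E\{|G_U(v',w')G(w,y)|^s\}\le CF(w,y)$. With \eqref{eq:app1}, this defines
a constant $C_1$ such that
\begin{equation}\label{eq:app2}
 F(x,y)\le C_1L^{3(d-1)}\kappa_L(z)\max_{|w-x|\le L+2}F(w,y),
 \qquad |x-y|\ge L+2 .
\end{equation}

\smallskip\noindent
3. As $z\to E$, $G_{\Lambda_L}(0,u;z)$ converges almost surely to
$G_{\Lambda_L}(0,u;E)$. Its $s$th power is uniformly integrable by Lemma
\ref{lem:apriori}. Hence $\kappa_L(z)\to\kappa_L(E)$. If
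\eqref{eq:criterion} holds, the factor in front of the maximum in
\eqref{eq:app2} is at most $1/2$ for all $z$ near $E$. Since $F\le C$,
iteration gives $F(x,y)\le C2^{-\lfloor|x-y|/(L+2)\rfloor}$, which is
\eqref{eq:FM}.
\end{proof}

\end{document}
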